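\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{problem*}{Problem}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\diff}{\operatorname{Diff}^1_\omega(M)}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Ergodicity of $C^1$-generic area-preserving diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $C^1$-generic area-preserving diffeomorphism of a closed connected oriented surface is ergodic. This is the $C^1$ version, in dimension two, of the theorem of Oxtoby and Ulam.
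\end{abstract}

\section{Introduction}

\subsection{Background and main results}

Let $M$ be a closed connected surface with an area form $\omega$, and let $\mu$ be the normalized area. Whether a typical area-preserving map is ergodic depends on the regularity.
\begin{itemize}
\item[--] Oxtoby and Ulam~\cite{ou} proved that a generic area-preserving homeomorphism is ergodic.
\item[--] In high regularity, the invariant discs around a non-degenerate elliptic point persist under perturbation~\cite{m}. Ergodicity is then not even dense.
\item[--] In the space $\diff$ of $C^1$-diffeomorphisms preserving $\omega$, Bonatti and Crovisier~\cite{bc} proved that the generic map is transitive. This does not exclude invariant sets of intermediate measure.
\end{itemize}
In the $C^1$ topology, ergodicity has been obtained with the help of hyperbolicity. After the work of Avila and Bochi~\cite{ab}, it was shown by Avila, Crovisier and Wilkinson~\cite{acw} that, in any dimension, a generic volume-preserving diffeomorphism with positive metric entropy is ergodic. On surfaces this only concerns Anosov maps, since by the theorem of Ma\~n\'e and Bochi~\cite{b} the other generic maps have zero Lyapunov exponents almost everywhere. So the following problem has remained open, in particular on every surface other than the torus. See~\cite{acw,c} for its context.

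\begin{problem*}
Is a generic diffeomorphism in $\diff$ ergodic?
\end{problem*}

We answer it positively.

\begin{maintheorem}
The ergodic diffeomorphisms form a dense $G_\delta$ subset of $\diff$.
\end{maintheorem}

Together with~\cite{b}, this gives:

\begin{corollary*}
A generic $f\in\diff$ either is Anosov, or has the area as an ergodic measure with both Lyapunov exponents equal to zero.
\end{corollary*}

The corollary may be compared with the work of Cheng, Crovisier, Gan, Wang and Yang~\cite{ccgwy}. In a generic homoclinic class without domination, they build a non-hyperbolic ergodic measure with full support. They perturb the derivative along a long periodic orbit to make it weak~\cite{bb}, and a Baire argument gives such orbits for the generic map itself. They then repeat the operation along longer and longer orbits, each of which shadows the previous one. The losses are summable, so the limit is ergodic~\cite{gikn}.

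Here the measure is prescribed, and we work with small squares visited by most of the orbits. In the spirit of their first step, we cancel the derivative along the orbit of such a square, and use the room thus gained to pass to a smaller square with a longer orbit, at a summable cost. The squares end up shadowing weak periodic orbits for more and more periods. The outcome is the following perturbation result, from which the Main Theorem follows by a Baire argument.

\begin{theoremalph}\label{thm:A}
Let $f\in\diff$. Assume that $\mu$-almost every point is non-periodic and has zero Lyapunov exponents. Then for any continuous function $\phi$ and any $\eta>0$, there are $g\in\diff$ arbitrarily close to $f$ and $n\geq1$ such that
\begin{equation}\label{eq:almost}
\int\Big|\frac1n\sum_{t=0}^{n-1}\phi\circ g^t-\int\phi\,d\mu\Big|\,d\mu<\eta .
\end{equation}
\end{theoremalph}

Two questions are left open: is the generic map weakly mixing, and does Theorem~\ref{thm:A} hold in higher dimension?

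\subsection{Tubes and sweeping sets}

A set is \emph{sweeping} if most orbits visit it. A \emph{tube} is a piece of orbit of a small square along which the derivative is close to a rotation at $k$ different times. As in the universal dynamics of Bonatti and D\'\i az~\cite{bd}, a $C^1$-small perturbation inserts in a tube any product of $k$ maps close to the identity. The proof has three parts.

In Section~\ref{s:transfer} we choose this product at random. Orbits then forget their position at each of their first $e^{ck}$ passages. So any part of a sweeping square which is not too small can be made sweeping.

In Section~\ref{s:few} we build a sweeping family of tubes whose cardinality is subexponential in $k$.

In Section~\ref{s:one} we create a weak saddle through each tube and slide the tube along an invariant manifold of this saddle. There $k$ becomes as large as we wish. An orbit given by generic transitivity can then carry the flow of one tube into another, however thin the connection is. When a single tube is left, the law of large numbers gives~\eqref{eq:almost}.

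\section{Preliminary}

\subsection{Generic properties}

\begin{theorem}[\cite{r,bc,b}]\label{thm:generic}
A generic $f\in\diff$ has countably many periodic points and is transitive. Moreover, either it is Anosov, or $\frac1n\log\|Df^n(x)\|\to0$ for $\mu$-almost every $x$.
\end{theorem}

\begin{proof}[Proof of the Main Theorem from Theorem~\ref{thm:A}]
Given $\phi$ and $\eta$, the set of $g$ satisfying~\eqref{eq:almost} for some $n$ is open. An Anosov map is approximated by smooth area-preserving ones~\cite{z}, which are ergodic~\cite{an}. Hence this set is dense, by Theorems~\ref{thm:generic} and~\ref{thm:A}. Let $\eta\to0$ and let $\phi$ run over a countable dense family. By the mean ergodic theorem, the intersection of these sets is the set of ergodic maps.
\end{proof}

From now on we fix $f$ and $\phi$ as in Theorem~\ref{thm:A}, with $|\phi|\leq1$, and two small numbers $\eps,\eta>0$. We will find $g$ at distance $C\eps$ from $f$ for which the left side of~\eqref{eq:almost} is at most $C\eta$. The letters $C,c$ denote positive constants that depend only on $f$, and $C_\eps$ may also depend on $\eps$. All the diffeomorphisms preserve the area. Discs, squares, rotations and affine maps are read in a fixed finite atlas of area-preserving charts. We let $\Lambda\geq4$ be a Lipschitz constant for $g^{\pm1}$, valid for all $g$ near $f$.

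\subsection{Perturbation lemmas about cocycles}

The first lemma is in the spirit of Bochi and Navas~\cite{bn}.

\begin{lemma}\label{l:steer}
There is a universal $c_0>0$ with the following property. Let $A_0,\dots,A_{n-1}\in SL(2,\mathbb R)$ satisfy $\log\|A_{n-1}\cdots A_0\|\leq c_0\eps n$. Then there are $B_t\in SL(2,\mathbb R)$ with $\|B_t-I\|\leq\eps$ such that $(B_{n-1}A_{n-1})\cdots(B_0A_0)$ is a rotation. Each product $(B_{t-1}A_{t-1})\cdots(B_0A_0)$ has norm at most $\max_{u<v}\|A_{v-1}\cdots A_u\|$.
\end{lemma}

\begin{proof}
Consider the action on the upper half-plane, with base point $o=i$, so that $d(o,Ao)=2\log\|A\|$. Any point $w$ can be sent to any point at distance $u\leq1$ from it by a matrix $Cu$-close to the identity. Indeed, after conjugating by a rotation we have $w=iy$ with $y\leq1$, and a map $z\mapsto az+b$ with $|a-1|+|b|\leq Cu$ is suitable.

Put $P_t=A_{t-1}\cdots A_0$. Let $\gamma\colon[0,n]\to\mathbb H$ be the geodesic from $o$ to $P_n^{-1}o$; its speed is at most $2c_0\eps$. Choose $B_t$ sending $P_{t+1}\gamma(t)$ to $P_{t+1}\gamma(t+1)$. The $t^{\text{th}}$ perturbed product sends $o$ to $P_t\gamma(t)$, which is $o$ for $t=n$. The bound follows from the convexity of $u\mapsto d(o,P_t\gamma(u))$.
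\end{proof}

\begin{lemma}\label{l:franks}
Let $D$ be a small disc centered at $x$ on which $\|Dg-Dg(x)\|\leq\eps$, and let $B\in SL(2,\mathbb R)$ satisfy $\|B-I\|\leq\eps$. One can modify $g$ inside $D$, keeping $g(x)$ and changing $Dg$ by at most $C\eps$, so that it becomes affine on $\frac14D$ with linear part $B\,Dg(x)$. If $g$ is already this affine map on $D$, nothing is changed.
\end{lemma}

\begin{proof}
Compose $g$ with the inverse of the affine map and rescale $D$ to the unit disc. We get a map that fixes $0$ and is $C\eps$-close to the identity. It has a generating function of $C^2$-norm at most $C\eps$. Multiply this function by a cut-off that vanishes on $\frac13D$ and equals $1$ outside $\frac23D$.
\end{proof}

\subsection{Tubes, sweeping sets and systems}

\begin{definition}
A \emph{tube of order $\Theta$ and size $r$} for $g$ consists of a square $Q$ of side $2r$, its \emph{chamber}, and a finite interval of integers $I\ni0$. Denoting by $\widehat Q$ the concentric closed disc of radius $\Theta^{20}r$, we require that the \emph{floors} $g^t(\widehat Q)$, $t\in I$, are small and pairwise disjoint. A time $t\in I$ is \emph{neutral} if on $\widehat Q$ the derivative $Dg^t$ is at distance less than $\eps$ from a fixed rotation. The number of neutral times is the \emph{capacity}.
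\end{definition}

Orders will always be large. Tubes persist under small perturbations. We identify each floor with $\widehat Q$ through $g^t$, so the chamber has a copy on every floor. Cutting $I$ into subintervals divides the tube into \emph{slots}, which can be used independently.

A compactly supported diffeomorphism $\psi$ of $\widehat Q$ has \emph{cost at most $k$} if it is a product $\psi_k\circ\dots\circ\psi_1$ of such maps with $\|D\psi_i-\mathrm{Id}\|\leq\eps$. Given neutral times $t_1<\dots<t_k$, we \emph{insert} $\psi$ by replacing $g$ with $g\circ g^{t_i}\psi_ig^{-t_i}$ on the floor $t_i$. The new map is conjugate to $g\circ\psi$, where $\psi$ acts on a single floor of the slot. The conjugacy preserves the area and each floor of the slot, and is the identity elsewhere. So statements about measures may be checked for $g\circ\psi$.

An insertion, or an application of Lemma~\ref{l:franks}, turns a map $C\eps$-close to $f$ into a map $C'\eps$-close to $f$, since $Df$ is almost constant on its support. These modifications will form at most six successive layers, and within a layer their supports are disjoint. All the other perturbations are arbitrarily small. So the final map is $C\eps$-close to $f$.

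\begin{definition}
A set $Y$ is \emph{$(T,\Delta)$-sweeping} for $g$ if $\mu\big(\bigcup_{0\leq t<T}g^{-t}Y\big)\geq1-\Delta$.
\end{definition}

We use the following facts without further mention.
\begin{itemize}
\item[--] The property is the same for $g$, for $g^{-1}$, and for $g\circ\psi$ with $\psi$ supported in $Y$.
\item[--] Modifying $g$ on a set $Z$, or removing $Z$ from $Y$, increases $\Delta$ by at most $T\mu(Z)$.
\item[--] If $\mu(\partial Y)=0$, a small perturbation of $g$ increases $\Delta$ arbitrarily little.
\end{itemize}

A \emph{system} is a family of $H$ disjoint tubes with the same order and size, such that the union $\cQ$ of their chambers is $(T,\Delta)$-sweeping. We set
$$K=T\mu(\cQ).$$
When $H\leq\Theta$, moving the chambers to other floors of their tubes increases $K$ by less than $1$, which our estimates will absorb.

\section{Passing from a sweeping set to a smaller one}\label{s:transfer}

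\subsection{Random maps of logarithmic cost}

\begin{lemma}\label{l:resample}
For $\lambda\geq2$ there is a random compactly supported diffeomorphism $\psi$ of the open unit square, of cost at most $C_\eps\log\lambda$, with the following property. If $x$ is at distance at least $1/\lambda$ from the boundary, the law of $\psi(x)$ is $1/\lambda$-close in total variation to the uniform law.
\end{lemma}

\begin{proof}
Take a Whitney cover by discs $B_i$, whose radius $r_i$ is $\frac1{20}$ of the distance from the center to the boundary. The discs $10B_i$ split into a bounded number of classes of disjoint discs. For $|v|\leq4r_i$, cut off the Hamiltonian of the translation by $v$ between $7B_i$ and $10B_i$, and let $\tau_{i,v}$ be its time-one map. It has cost at most $C_\eps$, it is the translation by $v$ on $2B_i$, and its inverse is $\tau_{i,-v}$.

A \emph{step} does nothing with probability $\frac12$. Otherwise it picks a class at random and applies the maps $\tau_{i,v}$ of this class, with independent uniform vectors $v$. Its Markov operator $P$ is self-adjoint and non-negative on $L^2$, and
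$$\langle u-Pu,u\rangle\geq c\sum_ir_i^2a_i^2,$$
where $a_i^2$ is the variance of $u$ on $2B_i$.

We bound the variance of $u$ by the classical chain argument~\cite{j}. Join $B_i$ to a central disc $B_0$ by the discs $B_j$ that meet the segment from $B_i$ to the center. There are boundedly many of each dyadic size, and they satisfy $B_i\subset CB_j$. By Cauchy--Schwarz, the means $u_i$ of $u$ on $2B_i$ satisfy
$$|u_i-u_0|^2\leq C\sum_j(r_j/r_i)^{1/2}a_j^2 .$$
The disc $CB_j$ contains $O(2^n)$ discs $B_i$ of radius about $2^{-n}r_j$. Multiplying by $r_i^2$ and summing, we get $\operatorname{Var}(u)\leq C\sum_jr_j^2a_j^2$. So $P$ has a spectral gap.

A step changes the distance to the boundary by a factor at most $3$. With probability at least $c$, it sends the point to a uniform point of a disc whose radius is comparable to this distance. Hence after $C\log\lambda$ steps, the law of the point has density at most $\lambda^C$, up to a part of mass $1/(2\lambda)$. By the spectral gap, $C'\log\lambda$ further steps give the conclusion. Only finitely many discs can be reached in these steps, and we discard the others.
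\end{proof}

Thin rectangles are almost as cheap as squares. Suppose that a chamber of order $\Theta$ contains disjoint parallel rectangles of the same shape, with aspect ratio at most $\Theta^{20}$. Suppose each of them supports a map that has cost at most $k$ once the rectangle is mapped linearly to a square. Then
\begin{equation}\label{eq:thin}
\text{the union of these maps has cost at most }k+C_\eps\log\Theta .
\end{equation}
Indeed, let $h$ be a compactly supported diffeomorphism of $\widehat Q$, of bounded cost, which is linear hyperbolic on $\frac14\widehat Q$. For a suitable such $h$ and some $n\leq C\log\Theta$, the map $h^n$ is linear on $Q$ and sends the rectangles to squares. We apply $h^n$, then the maps of the squares simultaneously, then $h^{-n}$.

We will need to protect certain points. A set $E$ is \emph{$n$-thin} if, for every square $S$ and every $\lambda\geq2$, the set $E\cap S$ is covered by $n\log\lambda$ squares that are $\lambda$ times smaller than $S$. A set of $n$ points is $2n$-thin. A geometric sequence of ratio at most $\frac13$ on a line, together with its limit, is $C$-thin.

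Given disjoint chambers with union $\cQ$, the \emph{ideal orbit} of a point is the random sequence that follows $g$, except that at each passage through a chamber the point is replaced by an independent uniform point of that chamber.

\begin{lemma}\label{l:couple}
Consider disjoint tubes of order $\Theta$, size $r$ and capacity at least $C_\eps\log\Theta$, and a $\Theta$-thin set $E$ in each of them. One can insert a random map $\psi$, supported in $\cQ$ and equal to the identity within distance $r\Theta^{-20}$ of $E$, with the following property. Let $x$ be distributed according to $\mu$. Its orbit under $g\circ\psi$ can be coupled with its ideal orbit so that, except with probability
$$C\big(n\,\mu(\cQ)\,\Theta^2+k^2\big)\Theta^{-20},$$
they agree up to time $n$ as long as there have been at most $k$ passages.
\end{lemma}

\begin{proof}
Put $\lambda=\lfloor\Theta^{20}\rfloor$. Cut each chamber into $\lambda$ vertical strips, and apply in each strip an independent copy of the map of Lemma~\ref{l:resample}. Then do the same with $\lambda$ horizontal strips. At both stages, we do nothing in the strips that come within distance $r\Theta^{-20}$ of $E$. By~\eqref{eq:thin} the cost is at most $C_\eps\log\Theta$.

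At each stage, call \emph{exceptional} the points of the idle strips, and the points too close to the boundary of their strip for Lemma~\ref{l:resample} to apply. They have measure at most $C\Theta^2\mu(\cQ)/\lambda$. Every realization preserves $\mu$. So the probability of meeting an exceptional point before time $n$ is at most $Cn\mu(\cQ)\Theta^2/\lambda$.

We reveal the map of a strip when the orbit first enters it. A non-exceptional point that enters a new strip is sent to a uniform point of this strip, up to an error $1/\lambda$. So we compare with the process in which each stage chooses a fresh uniform point of the strip. In that process the horizontal strip is uniformly distributed, and so is the point that leaves the chamber: it is the ideal orbit.

It remains to bound the probability that this process uses a strip twice. At each passage, the horizontal strip is an old one with probability at most $k/\lambda$. The first return map to $\cQ$ preserves $\mu$, and all the chambers have the same area. So the next vertical strip is also an old one with probability at most $k/\lambda$.
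\end{proof}

\subsection{The transfer}

\begin{proposition}\label{p:transfer}
In the setting of Lemma~\ref{l:couple}, let $Y$ be a set disjoint from the tubes such that $Y\cup\cQ$ is $(T,\Delta)$-sweeping. Assume that, in each chamber, a proportion at least $p$ of the points meet $Y$ before they return to $\cQ$. Let $0<\zeta<\frac1{10}$ and $k=\lceil p^{-1}\log(1/\zeta)\rceil$, and assume that $T\mu(\cQ)$, $1/p$ and $1/\zeta$ are at most $\Theta$.
\begin{enumerate}
\item[(a)] For some realization of $\psi$, the set $Y$ is $\big(3kT/\zeta,\ \Delta/(1-\zeta)+2\zeta\big)$-sweeping.
\item[(b)] If there is only one tube, then for some realization of $\psi$ the set $Y$ is $\big(T+k/(\zeta r^2),\ \Delta+3\zeta\big)$-sweeping.
\end{enumerate}
The same holds if the assumption on $p$ is satisfied by $g^{-1}$ instead of $g$.
\end{proposition}

\begin{proof}
The ideal orbit avoids $Y$ after each of $k$ successive passages with probability at most $(1-p)^k\leq\zeta$. Over the times considered, the coupling fails with probability at most $\zeta$, since $n\mu(\cQ)$ and $k$ are at most $\Theta^5$.

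(a) The set $G$ of points that reach $Y\cup\cQ$ in less than $T$ iterates does not depend on $\psi$. By Markov's inequality, outside a set of measure $\Delta/(1-\zeta)$, an orbit spends in $G$ at least $2kT$ of its first $2kT/\zeta$ iterates. Before time $3kT/\zeta$, such an orbit meets $Y$ or makes $2k$ passages. So the bound on the measure holds on average over $\psi$.

(b) By Kac's lemma, the mean time between two passages of the ideal orbit is at most $1/\mu(Q)$. So $k$ returns take a time at most $k/(\zeta r^2)$, except with probability $\zeta$. We conclude in the same way.

For the last assertion, apply the result to $g^{-1}$.
\end{proof}

\subsection{Descent to a given point}

Iterating the transfer inside the tubes gives a much smaller target.

\begin{proposition}\label{p:descent}
Consider a system of order $\Theta$ and size $r$, with $H\leq\Theta^{1/10}$ and $K\leq\Theta^{1/2}$. Let $L\geq\Theta$, and assume that the capacities are at least $C_\eps\log L$. In each chamber, fix a point $z_i$ at distance at least $r\Theta^{-1/5}$ from the boundary, and a $\Theta$-thin set $E_i\ni z_i$. Let $Q_i'$ be the square of size $re^{-L}$ centered at $z_i$, placed just before or just after the tube, as we wish for each $i$.

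Then one can insert maps, supported in the chambers and equal to the identity near $E_i$ and on $\frac12Q_i'$, so that $\bigcup Q_i'$ is $(T',\Delta+\Theta^{-1/20})$-sweeping with $T'\mu(\bigcup Q_i')\leq L^5$.
\end{proposition}

\begin{proof}
Each step below replaces one square by another in every tube. We treat the tubes one at a time by Proposition~\ref{p:transfer}(b), counting the current squares of the other tubes in $Y$. Successive steps use adjacent slots, and progress towards the end of the tube at which $Q_i'$ lies.

\emph{Large steps.} Put $\Theta_0=\Theta$, $r_0=r$, and
$$\Theta_{j+1}=\Theta_j^{1.01},\qquad r_{j+1}=r_j\Theta_j^{-1/4}.$$
For $j\geq1$, the square of size $r_j$ centered at $z_i$ is a chamber of order $\Theta_j$. We pass from size $r_j$ to size $r_{j+1}$ with $p=\Theta_j^{-1/2}$ and $\zeta=\Theta_j^{-1/5}$.

If $Tr_j^2\leq\Theta_j^{1/2}$ before the step, then $Tr_j^2\leq\Theta_j^{0.9}$ during its $H$ transfers, and $Tr_{j+1}^2\leq\Theta_{j+1}^{1/2}$ after it. The step increases $\Delta$ by at most $3\Theta_j^{-1/10}$. We stop when $\Theta_j\geq L^5$. The total cost is at most $C_\eps\sum\log\Theta_j\leq C'_\eps\log L$. These maps are the identity within distance $rL^{-300}$ of $z_i$, hence on $Q_i'$.

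\emph{Small steps.} Let $r_*$ be the size reached. Choose $J\leq2L$ and $\rho\in(r_*/6,r_*/3]$ such that $re^{-L}=\frac32\,2^{-J}\rho$, and put
$$S_j=z_i+2^{-j}\rho\,\big([1,3]\times[-1,1]\big),\qquad 0\leq j\leq J .$$
We pass successively to $S_0,S_1,\dots,S_J$ and $Q_i'$, with $p=1/36$, $\zeta=L^{-3}$ and order $L^5$. Only two slots are used, one for even $j$ and one for odd $j$.

Squares of the same parity are disjoint, $S_j\cap S_{j+1}$ is one eighth of $S_j$, and $Q_i'$ covers a quarter of $S_J$ and meets no other $S_j$. So at each step a proportion at least $p$ of the current square is sent directly to the next one, either by $g$ or by $g^{-1}$. By~\eqref{eq:thin}, all the maps of one slot have together a cost at most $C_\eps\log L$. They are the identity on $\frac12Q_i'$.

At each step, the product of $T$ by the area of the current square grows by at most $L^4$, and then it is divided by $4$ when we pass from $S_j$ to $S_{j+1}$. So it stays below $CL^4$. Finally, these steps increase $\Delta$ by at most $3H(J+2)L^{-3}\leq1/L$.
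\end{proof}

\section{Sweeping by few tubes}\label{s:few}

In this section we prove the following result.

\begin{proposition}\label{p:few}
Let $C_2$ be a large constant. There are an integer $m$ and a sequence of perturbations $g$ of $f$, having systems of order $\Theta\to\infty$, such that:
\begin{enumerate}
\item $\Delta\leq C\eta$, $HK=\Theta^{o(1)}$, the size $r$ is at least $\Theta^{-30}$, and the capacities are at least $C_2\log\Theta$;
\item $g$ is affine on the $r$-neighborhood of each floor;
\item $\frac1m\int\log\|Dg^m\|\,d\mu\leq c_0\eps\eta/8$.
\end{enumerate}
\end{proposition}

\subsection{Good points and short tubes}

Put $\xi_m=\frac1m(1+\log\|Df^m\|)$. By assumption $\int\xi_m\,d\mu\to0$. Let $g$ be close enough to $f$, depending on $m$, and assume that the first $t$ iterates of $y$ stay close enough to those of $x$. Averaging over the $m$ ways of cutting the orbit into blocks of length $m$, we get
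\begin{equation}\label{eq:sub}
\log\|Dg^t(y)\|\leq\sum_{s<t}\xi_m(g^sx)+Cm .
\end{equation}
Put $a=10^{-4}c_0\eps$. We choose successively:
\begin{itemize}
\item[--] $m$ such that $\int\xi_m\,d\mu\leq\eta^2a$, and an integer $l$ such that $Cm\leq al$;
\item[--] $\beta=1/(200\,lC_2)$, and $m'$ such that $\int\xi_{m'}\,d\mu\leq\eta^2\beta/100$.
\end{itemize}
Let $\varphi=\xi_m/a+100\,\xi_{m'}/\beta$. A point $x$ is \emph{good} for $g$ if $\sum_{s<t}\varphi(g^sx)\leq2t$ for all $t$, and \emph{very good} if these sums are at most $t$. By the maximal inequality, for any $g$, the points that are not very good have measure at most $2\eta^2$.

\begin{lemma}\label{l:short}
For any $k_0$ there are $N$, $n_0$, a map $f_1$ arbitrarily close to $f$, and a finite union $W$ of disjoint closed discs such that:
\begin{enumerate}
\item the sets $f_1^{-t}(W)$, $0\leq t\leq n_0$, are disjoint, and $Df_1^{-t}$ is a constant rotation on each disc for $k_0$ values of $t\geq1$;
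\item $W$ is $(2N,3\eta)$-sweeping, $\mu(W)\leq1/N$, and $N$ consecutive iterates of a point meet $W$ at most twice;
\item $\sum_{s<t}\varphi(f_1^sx)<2t$ for all $x\in W$ and $1\leq t\leq N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an arbitrarily small $\eps_1$, a large $m_1$, and $n_0=k_0m_1$. Call $x$ \emph{admissible} if the first $k_0$ blocks of length $m_1$ of its orbit satisfy the assumption of Lemma~\ref{l:steer} for $\eps_1$, and $f^{n_0}x$ is very good for $f$. If $m_1$ is large, the admissible points have measure at least $1-3\eta^2$.

Let $D$ be a small disc centered at an admissible point and disjoint from its first $n_0$ iterates. By Lemmas~\ref{l:steer} and~\ref{l:franks}, a $C\eps_1$-perturbation inside $D,\dots,f^{n_0-1}(D)$ makes $f^{m_1},f^{2m_1},\dots,f^{n_0}$ isometric on a concentric disc $D'$. The ratio $\kappa=\mu(D')/\mu(D)$ depends only on $n_0$.

Take a Rokhlin tower of large height $N$, with an open base of measure at least $(1-\eta)/N$. On most of its levels, the non-admissible points have measure at most $\eta/N$. Choose $\lceil4\kappa^{-1}\log(1/\eta)\rceil$ such levels, more than $n_0$ apart from each other and from the top, and treat them from the bottom up.

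On a chosen level, let $U$ be the open set of points that have not gone through a disc $D'$ lower in the tower. If $\mu(U)>2\eta/N$, pack in $U$ finitely many disjoint small discs $D$ centered at admissible points, with total measure at least $\mu(U)/4$, and perturb as above. This multiplies $\mu(U)$ by at most $1-\kappa/4$. At the end, $\mu(U)\leq2\eta/N$.

Let $f_1$ be the resulting map and $W$ the union of the discs $f_1^{n_0}(D')$. A passage through the tower meets $W$ at most once, and the passages that meet it fill a measure at least $1-3\eta$. This gives item 2. Item 3 holds if the discs $D$ are small enough, since the orbits of $f_1$ then follow those of $f$ during $N$ iterates.
\end{proof}

\subsection{Quantitative aperiodicity}

The next lemma is an elementary relative of the estimates of Kaloshin and Hunt~\cite{kh}.

\begin{lemma}\label{l:noise}
There are maps $g\to f_1$, indexed by $q\to\infty$, such that outside a set of measure $o(1)$ the first $2^q$ iterates of a point are at mutual distances at least $s=2^{-2q^3}$.
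\end{lemma}

\begin{proof}
Put $\rho_j=2^{-q^2(j+1)}$. For $0\leq j\leq q$, cover $M$ by discs of radius $c\rho_{j-1}$ whose enlargements by a factor $4$ split into boundedly many disjoint classes. In each enlarged disc, apply a cut-off translation by an independent vector, uniform among the vectors of length at most $c\rho_{j-1}/q^2$. Let $\psi$ be the product of all these maps, and $g=\psi\circ f_1$. All the partial products are $C/q$-close to the identity.

Choose also $x$ at random. Let $\pi_j$ be the probability that $d(g^kx,x)<\rho_j$ for some $1\leq k\leq2^j$. Fix $k$, and consider the disc of level $j$ that contains the point when this level is applied at the $k^{\text{th}}$ iterate.

Suppose the orbit has not met the support of its translation at an earlier iterate. Conditionally on the other data, $g^kx$ is then a bi-Lipschitz function of its vector. So it is $\rho_j$-close to $x$ with probability at most $Cq^42^{-2q^2}$.

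Otherwise $d(g^ix,g^kx)<\rho_{j-1}/2$ for some $1\leq i<k$, provided $c$ is small. If moreover $d(g^kx,x)<\rho_j$, then $d(g^ix,x)<\rho_{j-1}$. One of the numbers $i$ and $k-i$ is at most $2^{j-1}$. Since $\mu$ is invariant, we obtain, with $\pi_{-1}=0$,
$$\pi_j\leq2^{j+1}\pi_{j-1}+C2^jq^42^{-2q^2}.$$
Hence $\pi_q\leq2^{-q^2}$ for large $q$. As $2^q\pi_q\to0$ and $\rho_q\geq s$, a suitable realization has the required property.
\end{proof}

\subsection{Lengthening the tubes: proof of Proposition~\ref{p:few}}

The constants $t_0$, $\varrho$ and $\Theta_*$ below depend only on the constants chosen before Lemma~\ref{l:short}. We apply that lemma with $k_0=\lceil C_\eps\log\Theta_*\rceil$, then Lemma~\ref{l:noise}, and we let $q\to\infty$. Put $T=2^q$ and $r_*=s^2$.

\paragraph{Step 1: a sparse system.}
Let $W'$ be the set of good points of $W$ whose first $T$ iterates are $s$-separated. By item 3 of Lemma~\ref{l:short}, a point of $W$ is good as soon as one of its first $N$ iterates is very good. By item 2, we get $\mu(W\setminus W')\leq4\eta^2/N+o(1)$. So $W'$ is $(2N,4\eta)$-sweeping. By Markov's inequality, outside a set of measure $9\eta$, an orbit of length $T$ is $s$-separated and visits $W'$ at least $T/(5N)$ times.

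Cover $W$ by a grid of squares of size $r_*$. Keep those that meet $W'$, and mark a point of $W'$ in each. Two of them, with marked points $x\neq x'$, are \emph{in conflict} if $d(g^tx,x')\leq C_*r_*$ for some $0\leq t\leq3q^4$. Here $C_*$ is a large constant independent of $q$. For a given $x$ there are $O(q^4)$ such points $x'$.

Select each square independently with probability $5N\log(1/\eta)/T$. The following bounds hold in expectation.
\begin{itemize}
\item[--] The points that meet no selected square before time $T$ have measure at most $10\eta$.
\item[--] The selected squares have measure at most $10\log(1/\eta)/T$.
\item[--] The selected squares involved in a conflict with another selected square have measure $o(1/T)$.
\end{itemize}
Fix a selection that satisfies the three bounds up to a factor $4$, and remove the squares in conflict. By item 1 of Lemma~\ref{l:short}, the remaining squares and their first $n_0$ preimages form a system of order $\Theta_*$ and capacity $k_0$. It satisfies
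$$\Delta\leq41\eta,\qquad K\leq40\log(1/\eta),\qquad H\leq r_*^{-2}.$$

\paragraph{Step 2: cancelling the derivative.}
Let $x$ be a marked point of this system and $\Xi_i=\log\|Dg^l(g^{il}x)\|$. Since $x$ is good, \eqref{eq:sub} gives $\sum_{i<j}\Xi_i\leq3alj$ for all $j$. Call $jl$ a \emph{rest time} if
$$\Xi_i+\dots+\Xi_{j-1}\leq c_0\eps l(j-i)\quad\text{for all }i<j .$$
The indices $j\leq n$ that fail this condition are covered by disjoint intervals on which the average of $\Xi$ exceeds $c_0\eps l$. So there are at most $n/1000$ of them.

Apply Lemma~\ref{l:steer} between consecutive rest times. The perturbed product from time $0$ to any rest time is then a rotation. By~\eqref{eq:sub} applied with $m'$, the unperturbed product over any subinterval of $[0,t]$ has norm at most $e^{\beta t/50+Cm'}$. So the perturbed products up to time $t$ have norm at most $e^{\beta t/10}$, once $t\geq t_0$.

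We realize this perturbation by Lemma~\ref{l:franks} in the discs
$$D_t=B(g^tx,Re^{-\beta t}),\qquad 0\leq t\leq2q^4,\qquad R=\varrho r_* .$$
Before the perturbation, \eqref{eq:sub} shows that $g^{-t}(2D_t)$ lies within distance $C_*r_*$ of $x$. There is no conflict, and the orbits of the marked points are $s$-separated. Hence all these discs are disjoint from each other and, for $t\geq1$, from the tubes of Step 1. Their total measure is at most $CHR^2/\beta$. This is less than $\eta/T$ if $\varrho$ is small, so $\Delta$ increases by at most $\eta$.

Put $t_j=1.01^jt_0$ and $\Theta_j=e^{\beta t_j}$. Let $J$ be the first index with $t_J\geq q^4$. For $j\leq J$, the interval $[t_j,t_{j+1})$ contains at least $t_j/(200\,l)=C_2\log\Theta_j$ rest times. Let $Q_j$ be the square centered at $x$ of size
$$r_j=Re^{-2\beta t_{j+1}}\Theta_j^{-20}.$$
Up to time $t_{j+1}$, the images of the disc of radius $\Theta_j^{20}r_j$ stay in the discs $\frac18D_t$. So the iterates of $Q_j$ with times in $[t_j,t_{j+1})$ form a tube of order $\Theta_j$, in which the rest times are neutral.

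\paragraph{Step 3: the transfers.}
We apply Proposition~\ref{p:transfer}(a) to all the marked points simultaneously. First we pass from the squares of Step 1 to the squares $Q_0$, with $\zeta=\eta$ and $p=\frac14(r_0/r_*)^2$. This number $p$ is a constant, and it determines $\Theta_*$. The new value $K_0$ of $K$ is bounded in terms of $\eta$ alone.

Then we pass from $Q_j$ to $Q_{j+1}$, for $j<J$, with $\zeta=2^{-j}\eta$ and $p=(r_{j+1}/r_j)^2\geq1/\Theta_j$. The total area is multiplied by $p$, so $K_{j+1}\leq\zeta^{-2}K_j$. Thus $K_j\leq K_0(2^j/\eta)^{2j}$. If $t_0$ is large, this is less than $\Theta_j$ for all $j$, and every transfer is allowed. The losses are summable, so $\Delta\leq C\eta$ at the end.

The tubes of the squares $Q_J$ have not been used. They form a system of order $\Theta=\Theta_J\geq e^{\beta q^4}$. Since $\log H=O(q^3)$ and $\log K_J=O(\log^2q)$, item 1 holds. Item 2 holds by construction. Finally, $g$ is arbitrarily close to $f$ outside a set whose measure tends to $0$, which gives item 3.\qed

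\section{Weak periodic orbits and reduction to a single tube}\label{s:one}

\subsection{Anchored systems}

We fix a constant $C_3$, depending only on $\eps$, such that a capacity $\frac12C_3\log\Theta$ is enough for Proposition~\ref{p:descent} with $L=\Theta^3$.

\begin{definition}\label{d:anchored}
Consider a system of order $\Theta$ and size $r>e^{-\Theta}$, with capacities at least $C_3\log\Theta$ and $HK\leq\Theta^{1/10}$. It is \emph{anchored} if the following holds.
\begin{enumerate}
\item For $i\geq2$, the center $z_i$ of the first floor of the $i^{\text{th}}$ tube lies on the unstable manifold of a saddle of period $\tau_i\leq\Theta$, and
$$\sup_{n\geq0}\ \log\|Dg^{-\tau_i}(g^{-n\tau_i}z_i)\|<c_0\eps\tau_i .$$
The set $\{g^{-t}z_i:t\geq1\}$ is the \emph{track} of this tube.
\item The first tube satisfies the same condition with time reversed. So $z_1$ is on its last floor, and its track is a forward orbit.
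\item The tracks are at distance more than $e^{-\Theta}$ from a compact set $Z$ that contains the tubes.
\end{enumerate}
\end{definition}

From the first anchored system on, all the insertions and all the applications of Lemma~\ref{l:franks} will be supported in the successive sets $Z$, which increase. By the continuity of local invariant manifolds, an anchored system persists under small perturbations, after moving the centers slightly.

\begin{proposition}\label{p:anchor}
Some perturbation of $f$ has an anchored system of arbitrarily large order with $\Delta\leq C\eta$.
\end{proposition}

\begin{proof}
We start from Proposition~\ref{p:few}, with $C_2$ large in terms of $\eps$.

\emph{Choice of the loops.} An \emph{excursion} of a chamber $Q_i$ is the orbit of a point $x\in Q_i$ until its first return $x'=g^\tau x$ to this same chamber. Put $L_0=HT/\eta$. Let $G_i$ be the set of $x\in Q_i$ such that
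$$\tau\leq L_0\quad\text{and}\quad\log\|Dg^\tau(x)\|\leq c_0\eps\tau/2 .$$
Discard the chambers with $\mu(G_i)<\eta/(HL_0)$. We claim that this increases $\Delta$ by at most $3\eta$. Indeed, a point that enters a discarded chamber $Q_i$ before time $T$ lies in an excursion of $Q_i$, and there are three cases.
\begin{itemize}
\item[--] The excursion is longer than $L_0$. By Kac's lemma, such points have measure at most $HT/L_0=\eta$.
\item[--] It starts in $G_i$. Such points have measure at most $\eta$.
\item[--] It violates the bound on the derivative. As $\tau\geq\log\Theta$, the average of $\frac1m\log\|Dg^m\|$ along it exceeds $c_0\eps/4$. By the two-sided maximal inequality, such points have measure at most $\eta$.
\end{itemize}

For the remaining chambers, $\mu(G_i)\geq\Theta^{-o(1)}r^2$. Choose independent uniform points $x_i\in G_i$. The expected number of visits of the excursion of $x_j$ to a set $S$ is at most $\mu(S)/\mu(G_j)$, and the density of $x_j'$ is at most $1/\mu(G_j)$. So with positive probability the following holds for all $i$.
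\begin{itemize}
\item[--] The excursions visit the square $2Q_i$ at most $\Theta^{o(1)}$ times in total.
\item[--] The $r\Theta^{-1/10}$-neighborhood of the segment $[x_i,x_i']$ is contained in $Q_i$ and meets no excursion of a point $x_j$ with $j\neq i$.
\end{itemize}

\emph{Closing.} Inside this neighborhood, take a thin rectangle around the segment. By~\eqref{eq:thin} and a chain of $O(\log\Theta)$ cut-off translations, it supports a map of cost $C_\eps\log\Theta$ that sends $x_i'$ to $x_i$ and is a translation near $x_i'$. We insert it in the last slot of the tube if $i\geq2$, and in the first slot if $i=1$.

The tubes are affine, so we obtain distinct periodic orbits, with periods $\tau_i$ and the same derivative as the excursions. We compose with a map of bounded cost that is linear near the periodic point. By the polar decomposition, we can choose it so that each orbit is a saddle with an eigenvalue at least $3$.

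Let $\tau$ be the largest period; then $\tau\leq L_0\leq\Theta^{62}$. Iterating until one of two points of these orbits reaches some $x_i'$, we see that their distance is at least $r\Theta^{-1/10}\Lambda^{-\tau}$. By Lemma~\ref{l:franks} with $B=I$, we make $g$ affine near the orbits, using discs of radius $\rho=r\Theta^{-1}\Lambda^{-\tau}$. This changes nothing in the unused slots, and it increases $\Delta$ by $o(1)$.

For $i\geq2$, let $z_i$ be a point of the first floor, on the unstable line of the saddle, at distance $d=\rho\Lambda^{-3\tau}$ from it. Define $z_1$ in the same way on the last floor, using the stable line. The tracks stay in the affine regions. Two of their points that are close to the same periodic point, one of which is in the first period of its track, are at distance at least $d\Lambda^{-\tau-1}/2$.

\emph{Descent.} In each chamber, the passages of the periodic orbits and of the tracks form $\Theta^{o(1)}$ geometric sequences, hence a $\Theta$-thin set. We protect these sets and apply Proposition~\ref{p:descent} at the points $z_i$, with $L=\Theta^{70}$. In each tube we leave unused a slot of capacity $C_3\log\Theta'$, where $\Theta'=L^{200}$, at the end adjacent to the track. This is possible if $C_2$ is large.

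In these slots, the squares of size $re^{-L}$ centered at $z_i$ define tubes of order $\Theta'$. Their floors have diameter much smaller than $d\Lambda^{-\tau}$. So they form an anchored system, for which $Z$ is a small neighborhood of the tubes.
\end{proof}

\subsection{Sliding along the tracks}

\begin{lemma}\label{l:slide}
Consider an anchored system of order $\Theta$ and size $r$, and $\Theta$-thin sets $E_i\ni z_i$ in its chambers. After a perturbation there is an anchored system with the same number of tubes, of order $\Theta'=\Theta^{600}$, such that $HK\leq\Theta'^{1/30}$ and $\Delta$ has increased by at most $2\Theta^{-1/20}$.

Its chambers are carried isometrically, along the tracks, onto concentric subsquares $Q_i'$ of the old chambers. The perturbation consists of:
\begin{enumerate}
\item modifications that preserve the tracks, in discs that the dynamics carries into the $r/\Theta$-neighborhood of some $z_i$, forwards if $i\geq2$ and backwards if $i=1$;
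\item insertions in the halves of the old tubes adjacent to the tracks, supported in the chambers and equal to the identity near $E_i$ and on $\frac12Q_i'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We describe the case $i\geq2$; for $i=1$ one reverses time. By item 3 of Definition~\ref{d:anchored} and the Lipschitz bound, the point $g^{-t}z_i$ is at distance at least $e^{-\Theta}\Lambda^{-t}$ from all the other points of the tracks.

Consider the first $\lceil C_3\log\Theta'\rceil$ periods of each track. They last less than $\Theta^2$ iterates. Apply Lemma~\ref{l:steer} to each of these periods, and realize the perturbation by Lemma~\ref{l:franks} in discs of radius $e^{-2\Theta}\Lambda^{-\Theta^2}$. These discs are disjoint from each other and from $Z$, and their measure is negligible compared with $1/(T\Theta)$. The map is now affine along these pieces of track, and isometric over each period.

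Put $L=\Theta^3$, and let $Q_i'$ be the square of size $re^{-L}$ centered at $z_i$. Its preimages along the piece of track form a tube of order $\Theta'$, with a neutral time in each period. Proposition~\ref{p:descent} makes the squares $Q_i'$ sweeping, with $K\leq L^5$. We add the discs to $Z$. What remains of the tracks is at distance more than $e^{-\Theta'}$ from the new set $Z$, and it has not been modified.
\end{proof}

\subsection{Merging two tubes}

An orbit that joins two chambers may cross the chambers too often to be protected. We thin it out by shortcuts, as in the connecting lemmas of Hayashi~\cite{h} and of Bonatti and Crovisier~\cite{bc}.

Endow the interior of each chamber with the length metric whose density is the inverse of the distance to the boundary. Distinct chambers are at infinite distance. The \emph{central ball} of a chamber is the ball of radius $\frac12$ about its center. After a map has been inserted, each passage of an orbit has an \emph{arrival} point and a \emph{departure} point.

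\begin{lemma}\label{l:shortcut}
Let $y_0,\dots,y_n$ be the successive passages of an orbit through the open chambers. Assume that $y_0$ and $y_n$ lie in the central balls of two different chambers. One can insert maps of cost at most $C_\eps$, supported in the chambers, so that the orbit arriving at the first of these two centers eventually departs from the second.

Its arrival points are $1$-separated, and so are its departure points. Apart from the two centers, the former are among $y_1,\dots,y_n$ and the latter are among $y_0,\dots,y_{n-1}$.
\end{lemma}

\begin{proof}
Regard each passage as a pair (arrival, departure) equal to $(y_j,y_j)$. Replace the first arrival and the last departure by the two centers.

Go through the list forwards. Keep the current arrival, and pair it with the departure of the last passage whose arrival is within distance $1$ of it. Delete the passages in between, and continue with the next one. The remaining arrivals are $1$-separated.

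Now go through the new list backwards. Keep the current departure, and pair it with the arrival of the first passage whose departure is within distance $1$ of it. Delete the passages in between, and continue with the preceding one. The remaining departures are $1$-separated too. In each pair the two points are at distance at most $3$, and each departure still leads to the next arrival under $g$.

It remains to send each arrival to its departure. A ball of radius $20$ contains boundedly many of these points. Near each departure choose a parking point, uniformly far from the other parking points and from all the arrivals and departures. Split the pairs into boundedly many classes in which the balls of radius $10$ about the arrivals are disjoint. Class by class, move each arrival to its parking point. Then, class by class, move each parking point to its departure. Each move can be made inside the corresponding ball, along a path of bounded length that stays uniformly far from the other occupied points. So it has bounded cost.
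\end{proof}

\begin{proposition}\label{p:merge}
An anchored system of order $\Theta$ with $H\geq2$ tubes can be turned into an anchored system with $H-1$ tubes, of order $\Theta'\geq\Theta^{600}$. The increase of $\Delta$ is at most $C\Theta^{-1/30}$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:generic}, after an arbitrarily small perturbation we may assume that $g$ is transitive. Take a shortest orbit segment going from the central ball of some chamber $i_0\geq2$ to the central ball of the first chamber. It meets no central ball in between.

Apply Lemma~\ref{l:shortcut}, using in each tube a slot at the end opposite to the track. We obtain an orbit $\Gamma$ that follows the track of $i_0$, crosses the chambers finitely many times, and then follows the track of the first tube. The insertions do not touch the tracks, and they do not affect the sweeping property.

Remove from each chamber a rim of width $r\Theta^{-1/2}$. This increases $\Delta$ by at most $CK\Theta^{-1/2}$. Let $E_i$ consist of $z_i$ and of the points of $\Gamma$ in the reduced chamber: arrivals if $i\geq2$, and departures if $i=1$. These points are $1$-separated, so there are at most $C\Theta^{1/2}$ of them. Apply Lemma~\ref{l:slide} with these sets; its inequalities leave ample room for the slight reduction of the chambers.

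We claim that $\Gamma$ survives. The insertions are the identity near its passages. If a point of $\Gamma$ lay in one of the discs of Lemma~\ref{l:slide}, then $\Gamma$ would arrive in the central ball of a chamber $i\geq2$, or depart from that of the first chamber. This only happens at $z_{i_0}$ and $z_1$. So the point is on one of the two tracks, which are preserved.

Thus some iterate of $g$ induces a local $C^1$-diffeomorphism $P$ that sends the center of the new chamber $i_0$ to the center of the new first chamber, without returning to the former. We now apply Lemma~\ref{l:slide} repeatedly, with $E_i=\{z_i\}$. Each time, the map between the two chambers is composed with isometries on both sides, and it is otherwise unchanged on the central halves of the new chambers. The two chambers always have the same size, which tends to $0$. So there is $p>0$, depending only on $P$, such that at all the late stages a proportion at least $p$ of the chamber $i_0$ is sent to the first chamber before it returns.

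Stop at an order $\Theta'$ much larger than $1/p$ and $H$. Apply Proposition~\ref{p:transfer}(b) to the tube $i_0$, with $\zeta=\Theta'^{-1/30}$ and with $Y$ equal to the union of the other chambers. The other tubes, which are unused, now form a system with
$$HK\leq\Theta'^{1/30}+Cp^{-1}H^2\Theta'^{1/30}\log\Theta'\leq\Theta'^{1/10}.$$
It is anchored. The orders increase rapidly, so the losses add up to at most $C\Theta^{-1/30}$.
\end{proof}

\subsection{The law of large numbers: end of the proof of Theorem~\ref{thm:A}}

By Proposition~\ref{p:anchor} and finitely many applications of Proposition~\ref{p:merge}, we obtain a map $g$ with a system reduced to one tube. Its order $\Theta$ is arbitrarily large, and $\Delta\leq C\eta$, $K\leq\Theta^{1/10}$.

For $y$ in the chamber $Q$, with first return time $\tau(y)$, consider the excursion $gy,\dots,g^{\tau(y)}y$. Let $A$ be the union of the excursions of length at most $T/\eta$. By Kac's lemma, $\mu(A)\geq1-\Delta-\eta$. Let $b$ be the mean of $\phi$ on $A$, and put $\widetilde\phi=(\phi-b)\mathbf 1_A$. Then
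$$\int\Big|\phi-\int\phi\,d\mu-\widetilde\phi\,\Big|\,d\mu\leq C\eta .$$
So it is enough to bound the Birkhoff averages of $\widetilde\phi$ in $L^1$.

The sum $X(y)$ of $\widetilde\phi$ along the excursion of $y$ satisfies $|X|\leq2T/\eta$ and $\int_QX\,d\mu=0$. Along the ideal orbit, these sums are independent and identically distributed. Put
$$n=\lceil KT\eta^{-8}\rceil,\qquad k=\lceil K^2\eta^{-9}\rceil,$$
and insert the random map $\psi$ of Lemma~\ref{l:couple}. Consider the orbit of a random point under $g\circ\psi$, up to time $n$.
\begin{itemize}
\item[--] It makes more than $k$ passages with probability at most $n\mu(Q)/k\leq2\eta$.
\item[--] The coupling with the ideal orbit fails with probability at most $\eta$, since $\Theta$ is large.
\item[--] By Kolmogorov's inequality, one of the first $k$ partial sums of the variables $X$ exceeds $\eta n$ in modulus with probability at most $4kT^2/(\eta^4n^2)\leq\eta$.
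\item[--] The two incomplete excursions at the ends contribute at most $4T/\eta\leq\eta n$.
\end{itemize}
Hence, for some realization of $\psi$,
$$\int\Big|\frac1n\sum_{t<n}\widetilde\phi\circ(g\circ\psi)^t\Big|\,d\mu\leq C\eta .$$
The map obtained by inserting $\psi$ is conjugate to $g\circ\psi$ by an area-preserving map that moves points inside arbitrarily small floors. As $\phi$ is continuous, it satisfies~\eqref{eq:almost} with $C\eta$ in place of $\eta$.

Finally we count the layers. They are the modifications in Step 2 of Section~\ref{s:few}, the insertions in Step 3 and in the closing of the loops, the linearization along the periodic orbits, the first descent, the modifications along the tracks, and the insertions in anchored tubes. The supports are disjoint within each layer; for the last two this is ensured by the set $Z$. So the final map is $C\eps$-close to $f$. Since $\eps$ and $\eta$ are arbitrary, Theorem~\ref{thm:A} is proved.\qed

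\begin{thebibliography}{99}
\bibitem{an} D. V. Anosov, Geodesic flows on closed Riemannian manifolds of negative curvature. \emph{Proc. Steklov Inst. Math.} 90 (1967).
\bibitem{ab} A. Avila and J. Bochi, Nonuniform hyperbolicity, global dominated splittings and generic properties of volume-preserving diffeomorphisms. \emph{Trans. Amer. Math. Soc.} 364 (2012).
\bibitem{acw} A. Avila, S. Crovisier and A. Wilkinson, Diffeomorphisms with positive metric entropy. \emph{Publ. Math. IH\'ES} 124 (2016).
\bibitem{b} J. Bochi, Genericity of zero Lyapunov exponents. \emph{Ergodic Theory Dynam. Systems} 22 (2002).
\bibitem{bb} J. Bochi and C. Bonatti, Perturbation of the Lyapunov spectra of periodic orbits. \emph{Proc. Lond. Math. Soc.} 105 (2012).
\bibitem{bn} J. Bochi and A. Navas, Almost reduction and perturbation of matrix cocycles. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014).
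\bibitem{bc} C. Bonatti and S. Crovisier, R\'ecurrence et g\'en\'ericit\'e. \emph{Invent. Math.} 158 (2004).
\bibitem{bd} C. Bonatti and L. J. D\'\i az, On maximal transitive sets of generic diffeomorphisms. \emph{Publ. Math. IH\'ES} 96 (2002).
\bibitem{ccgwy} C. Cheng, S. Crovisier, S. Gan, X. Wang and D. Yang, Hyperbolicity versus non-hyperbolic ergodic measures inside homoclinic classes. arXiv preprint (2015).
\bibitem{c} S. Crovisier, Dynamics of $C^1$-diffeomorphisms: global description and prospects for classification. arXiv:1405.0305.
\bibitem{gikn} A. Gorodetski, Yu. Ilyashenko, V. Kleptsyn and M. Nalsky, Nonremovability of zero Lyapunov exponents. \emph{Funct. Anal. Appl.} 39 (2005).
\bibitem{h} S. Hayashi, Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows. \emph{Ann. of Math.} 145 (1997).
\bibitem{j} D. Jerison, The Poincar\'e inequality for vector fields satisfying H\"ormander's condition. \emph{Duke Math. J.} 53 (1986).
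\bibitem{kh} V. Kaloshin and B. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I. \emph{Ann. of Math.} 165 (2007).
\bibitem{m} J. Moser, On invariant curves of area-preserving mappings of an annulus. \emph{Nachr. Akad. Wiss. G\"ottingen} (1962).
\bibitem{ou} J. Oxtoby and S. Ulam, Measure-preserving homeomorphisms and metrical transitivity. \emph{Ann. of Math.} 42 (1941).
\bibitem{r} C. Robinson, Generic properties of conservative systems. \emph{Amer. J. Math.} 92 (1970).
\bibitem{z} E. Zehnder, Note on smoothing symplectic and volume-preserving diffeomorphisms. \emph{Lecture Notes in Math.} 597 (1977).
\end{thebibliography}

\end{document}
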